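\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Ob}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\mf}{\mathfrak m}
\newcommand{\hf}{\mathfrak h}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}

\title[Observability from sets of codimension less than one]{Observability from Space--Time Sets of Codimension Less than One for Parabolic Equations with Lipschitz Coefficients}
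\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a parabolic equation on a bounded $C^{1,1}$ domain in $\R^n$
is observable from every Borel space--time set of Hausdorff dimension greater
than $n$. This threshold is sharp. The diffusion matrix is Lipschitz in
space and $\frac12$-H\"older in time, and the drift and the potential are
only bounded. For sets of positive measure we obtain a H\"older
interpolation inequality at one time, and the same form of the cost as for
open sets. We also prove observability from measurable subsets of the
lateral boundary, and from thick fractal sets in $\R^n$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec-intro}

\subsection{Main results}

Fix $n\ge1$, $T>0$ and a bounded connected $C^{1,1}$ domain
$\Omega\subset\R^n$. The equation studied in this paper is
\begin{equation}\label{eq-main}
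 \begin{cases}
  \partial_tu-\diver(A(x,t)\nabla u)+b(x,t)\cdot\nabla u+a(x,t)u=0
        &\text{in }\Omega\times(0,T),\\
  u=0&\text{on }\partial\Omega\times(0,T),\\
  u(\cdot,0)\in L^2(\Omega).
 \end{cases}
\end{equation}
The matrix $A$ is real and symmetric, and for some $L\ge1$,
\begin{equation}\label{eq-A}
 L^{-1}\Id\le A\le L\,\Id,\qquad
 |A(x,t)-A(y,s)|\le L\bigl(|x-y|+|t-s|^{1/2}\bigr).
\end{equation}
The coefficients $a$ and $b$ are bounded and measurable. They may be complex
valued, and so may $u$. We put
\[
 M=\norm a_\infty^{2/3}+\norm b_\infty^2,\qquad
 \omega=\norm a_\infty+L\norm b_\infty^2,\qquad K=1+T^{-1}+M.
\]
By the $L^p$ theory \cite[Chapter VII]{Lie}, the energy solution belongs to
$W^{2,1}_p(\Omega\times(\delta,T))$ for all $p<\infty$ and $\delta>0$. Thus
$u$ and $\nabla u$ are continuous on $\overline\Omega\times(0,T]$ and can be
integrated against singular measures.

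\begin{theorem}\label{thm-main}
Let $d>n$ and $m>0$. Let $\mu$ be a Borel measure on $\Omega\times(0,T)$, of
total mass at least $m$, such that
\begin{equation}\label{eq-frostman}
 \mu(B_r(x)\times I)\le r^d
 \quad\text{for all $x$, all $0<r\le1$ and all intervals with }|I|\le Tr.
\end{equation}
Then every solution of \eqref{eq-main}--\eqref{eq-A} satisfies
\begin{equation}\label{eq-obs}
 \norm{u(T)}_{L^2(\Omega)}
 \le\exp\bigl(CK\log(2+TK)+\omega T\bigr)\int|u|\dd\mu,
 \qquad C=C(\Omega,L,d,m).
\end{equation}
In particular, for every Borel set $D\subset\Omega\times(0,T)$ of Hausdorff
dimension greater than $n$ there is a constant $C_D$, independent of $u$, with
$\norm{u(T)}_{L^2(\Omega)}\le C_D\sup_D|u|$.
\end{theorem}

Dimension refers to the Euclidean metric of $\R^{n+1}$. The set $D$ need not
contain a product, and no condition is placed on its individual time slices.
For fixed $M$ and $T\le1$, the constant in \eqref{eq-obs} is at most $\e^{C/T}$.

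The closest earlier result is the theorem of M.~Wang and C.~Zhang \cite{WZ}.
It covers sets $D$ of positive Lebesgue measure when $A=\Id$, $b=0$, $a$ is
real and $\Omega$ is $C^2$, and it followed the one-dimensional theorem of
X.~Zhu \cite{Zhu}. Sets of positive measure had been treated for analytic
coefficients in \cite{AEWZ,EMZ}. For time-independent operators, spatial sets
of measure zero are allowed in \cite{BM,GLMO,HWW,Xie}, by means of spectral
inequalities. Theorem~\ref{thm-main} replaces positive measure by the optimal
condition on the dimension, for operators that are neither analytic nor
autonomous.

When the observation is spread over time slices of dimension greater than
$n-1$, the logarithm in \eqref{eq-obs} disappears. We call a Borel measure
$\nu$ on $\R^n$ a \emph{$d$-measure} if $\nu(B_r(x))\le r^d$ for all $x$ and
$0<r\le1$. For $0\le s<t\le T$ with $u(t)\ne0$, let
\begin{equation}\label{eq-Lambda}
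 \Lambda_{s,t}=1+\frac1{t-s}+M+
 \log\frac{\e^{\omega(t-s)}\norm{u(s)}_{L^2(\Omega)}}{\norm{u(t)}_{L^2(\Omega)}}.
\end{equation}

\begin{theorem}[One-time estimate and optimal cost]\label{thm-cost}
Let $d>n-1$ and $m>0$, and let $u$ solve \eqref{eq-main}--\eqref{eq-A}.

\textup{(i)} If $\nu$ is a $d$-measure on $\Omega$ with $\nu(\Omega)\ge m$, then
\begin{equation}\label{eq-one-time}
 \norm{u(t)}_{L^2(\Omega)}\le\Bigl(\frac Cm\Bigr)^{C\Lambda_{s,t}}
 \int|u(t)|\dd\nu,\qquad C=C(\Omega,L,d).
\end{equation}

\textup{(ii)} If $(\nu_t)$ is a measurable family of $d$-measures on $\Omega$
with $\int_0^T\nu_t(\Omega)\dd t\ge mT$, then
\begin{equation}\label{eq-cost}
 \norm{u(T)}_{L^2(\Omega)}\le\e^{CK+\omega T}
 \int_0^T\!\!\int|u(t)|\dd\nu_t\dd t,\qquad C=C(\Omega,L,d,m).
\end{equation}
In particular, \eqref{eq-cost} holds with $\int_D|u|\dd x\dd t$ on the right
for every measurable $D\subset\Omega\times(0,T)$ with $|D|\ge mT$.
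\end{theorem}

The one-time estimate in \cite{WZ} has the factor
$\exp(C\Lambda_{s,t}^{3/2})$. The exponent $1$ in \eqref{eq-one-time} is the
best possible. It turns the estimate into the H\"older inequality
\[
 \norm{u(t)}_{L^2(\Omega)}\le
 \Bigl(\e^{C(1+(t-s)^{-1}+M)}\int|u(t)|\dd\nu\Bigr)^{\theta}
 \bigl(\e^{\omega(t-s)}\norm{u(s)}_{L^2(\Omega)}\bigr)^{1-\theta},
\]
with $C$ and $\theta\in(0,1)$ depending only on $\Omega,L,d,m$. For bounded
time-dependent potentials such inequalities were known on open sets
\cite{PW,PWZ}. The constant in \eqref{eq-cost} has the form that global
Carleman estimates give for open sets \cite{FZ,DFGZ}, and the power
$\norm a_\infty^{2/3}$ cannot be lowered in general \cite{DZZ}. For $n=1$,
$A=1$, $b=0$ and slices of measure bounded below, the rate $\e^{C/T}$ is due
to \cite{Zhu}.

If the gradient is observed as well, the threshold $n$ applies to the
parabolic dimension. The lateral boundary has parabolic dimension $n+1$, so
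this includes boundary observation.

\begin{theorem}[Gradient and boundary observation]\label{thm-boundary}
Let $d>n$ and $m>0$. Let $\mu$ be a Borel measure on
$\overline\Omega\times(0,T)$, of total mass at least $m$, such that
$\mu(B_r(x)\times I)\le r^d$ whenever $0<r\le1$ and $|I|\le Tr^2$. Then
\eqref{eq-obs} holds with $|u|+|\nabla u|$ in place of $|u|$. In particular,
if $D\subset\partial\Omega\times(0,T)$ has surface measure at least $mT$, then
\[
 \norm{u(T)}_{L^2(\Omega)}\le\exp\bigl(CK\log(2+TK)+\omega T\bigr)
 \int_D|\partial_{\mathbf n}u|\dd S\dd t.
\]
\end{theorem}

Measurable boundary sets were previously handled through analyticity
\cite{AEWZ,EMZ} or through boundary spectral inequalities for a fixed
operator \cite{CLL}.

Our estimates are local, so they also apply in the whole space.

\begin{theorem}[Whole-space observability]\label{thm-Rn}
Let $u$ be an energy solution of \eqref{eq-main}--\eqref{eq-A} with
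$\Omega=\R^n$. Let $d>n-1$ and $m,R_0>0$, and let $\mathcal A\subset(0,T)$ be
measurable with $|\mathcal A|\ge mT$. If $(\nu_t)_{t\in\mathcal A}$ is a
measurable family of $d$-measures giving mass at least $m$ to every cube
$x+[0,R_0]^n$, then
\[
 \norm{u(T)}_{L^2(\R^n)}\le\e^{CK+\omega T}
 \int_{\mathcal A}\norm{u(t)}_{L^2(\nu_t)}\dd t,\qquad C=C(n,L,d,m,R_0).
\]
\end{theorem}

Taking $\nu_t$ proportional to Lebesgue measure on a thick set, one recovers
\cite[Theorem~1.2]{WZ} with an explicit cost.

Proposition~\ref{prop-sharp} shows that the ranges of $d$ in
Theorems~\ref{thm-main}--\ref{thm-boundary} cannot be enlarged. Two finer
questions are left open. We do not know whether the factor $\log(2+TK)$ is
needed when $M$ is large. We also do not reach the logarithmic gauges in the
critical dimension that are available for analytic time-independent operators
\cite{HWW,Xie}.

\subsection{Main difficulties and proof strategy}

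All four theorems follow from one estimate for sublevel sets. If the norm of
$u$ drops by at most $\e^{\Lambda}$ during a time $1/\Lambda$, then, on a
slightly shorter time interval,
\begin{equation}\label{eq-outline}
 \mu\bigl\{|u|\le\e^{-\alpha\Lambda}\norm{u(t_0)}_2\bigr\}\le C\e^{-\beta\alpha},
\end{equation}
with $C$ and $\beta$ independent of $\Lambda$. For elliptic equations this is
the theorem of Logunov and Malinnikova \cite{LM}, and we use their recursion
on the frequency. The independence of $\Lambda$ is essential here. The known
bounds for parabolic nodal and singular sets \cite{HL,HJ,HKM} have the right
dimensions, but their constants grow too fast for this purpose. For caloric
functions the constant in \cite{HKM} is $C^{\Lambda^4}$.

The first difficulty is the choice of scale. In \cite{WZ}, halving a frequency
$\lambda$ takes at least about $\sqrt\lambda$ dyadic scales, which is the
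origin of the exponent $3/2$. We work instead on boxes of width $r$ and duration
$r^2/\lambda$. On such boxes the frequency drops by a fixed proportion within a
bounded number of scales, outside a thin set. This requires a form of Poon's
monotonicity formula \cite{Poon,EFV} for Lipschitz coefficients whose errors
are small compared with $\lambda$; see Lemma~\ref{lem-frequency}.

The second difficulty is the size of the thin set. Logunov's simplex lemma
\cite{Log} shows that the points of almost maximal frequency lie near a
hyperplane. This is not enough for Theorem~\ref{thm-main}, since a set that is
flat at every parabolic scale can have Euclidean dimension larger than $n$.
We prove that, in the limit $\lambda\to\infty$, these points form a set of
\emph{codimension two} in space--time. The reason is that the limit of
$\lambda^{-1}\log|u|$ obeys a local maximum principle with respect to all
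Gaussian weights. If the set were larger, the Gaussian mass would concentrate
near at most two curves, and a small shift of the Gaussian would violate that
principle; see Lemma~\ref{lem-geometry}. For gradients of harmonic functions,
propagation of smallness near codimension two was obtained in \cite{FG}.

Once the frequency is bounded, the singular set again has codimension two.
Away from it, the sublevel set lies near a graph that is almost Lipschitz in
time. This gives \eqref{eq-outline}. A telescoping argument, with intervals
chosen by accumulated observation measure as in \cite{WZ}, then gives
observability.

\subsection{Notation}
We abbreviate $u(\cdot,t)$ to $u(t)$ and the spatial $L^2$ norm to
$\norm\cdot_2$. A point of $\R^{n+1}$ is written $X=(x_X,t_X)$, and
$B_r=B_r(0)$. The symbols $\nabla$ and $\nabla^2$ refer to the space
variables, $A:B=\tr(AB)$, and $\dim$ is the Euclidean Hausdorff dimension. We
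use the real inner product $\langle f,g\rangle=\operatorname{Re}\int f\bar g$.
The constants $C,c>0$ may change from line to line. The energy inequality for
\eqref{eq-main} says that
\begin{equation}\label{eq-energy}
 t\longmapsto\e^{-\omega t}\norm{u(t)}_2\quad\text{is nonincreasing.}
\end{equation}

\section{Reduction to a sublevel-set estimate}\label{sec-reduction}

\subsection{Sublevel sets and telescoping in time}

Given $t_0\in\R$ and $\Lambda\ge1$, we consider Borel measures $\mu$ on
$\R^{n+1}$ of three types. In each case the condition is required for all $x$
and all $0<r\le1$.
\begin{itemize}
\item[(I)] $d>n-1$, $\mu$ is carried by $\{t=t_0\}$, and
$\mu(B_r(x)\times\{t_0\})\le r^d$.
\item[(II)] $d>n$, and $\mu(B_r(x)\times I)\le r^d$ for intervals with
$|I|\le r/\Lambda$.
\item[(III)] $d>n$, and $\mu(B_r(x)\times I)\le r^d$ for intervals with
$|I|\le r^2/\Lambda$.
\end{itemize}
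These conditions persist when $\Lambda$ increases. The observed quantity is
$\Ob u=|u|$ for types I and II, and $\Ob u=|u|+|\nabla u|$ for type III.

\begin{theorem}[Sublevel-set estimate]\label{thm-sublevel}
Let $u$ solve \eqref{eq-main}--\eqref{eq-A} and let $\Lambda\ge1+M$. Assume that
\begin{equation}\label{eq-window}
 \Lambda^{-1}\le t_0\le T,\qquad u(t_0)\ne0,\qquad
 \norm{u(t)}_2\le\e^\Lambda\norm{u(t_0)}_2\quad(t_0-\Lambda^{-1}\le t\le t_0).
\end{equation}
If $\mu$ is of type \textup I, \textup{II} or \textup{III}, then for all $\alpha\ge0$,
\begin{equation}\label{eq-sublevel}
 \mu\bigl\{(x,t)\in\overline\Omega\times[t_0-c/\Lambda,t_0]:
 \Ob u\le\e^{-\alpha\Lambda}\norm{u(t_0)}_2\bigr\}\le C\e^{-\beta\alpha}.
\end{equation}
The constants $C,c,\beta>0$ depend only on $\Omega,L,d$.
\end{theorem}

The proof is completed in Subsection~\ref{subsec-global}. The next proposition
is the step that leads from such estimates to observability.

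\begin{proposition}[Telescoping]\label{prop-telescoping}
Let $\mf$ be a measure on $(0,T)$, of mass at least $m$, with
$\mf(I)\le C_0(|I|/T)^\kappa$ for all intervals $I$, where $\kappa>0$. Let
$\delta\in\{0,1\}$ and $\mathcal I\ge0$, and let $u$ be a solution. Suppose that
\begin{equation}\label{eq-tel-hyp}
 \min_{t\in I}\norm{u(t)}_2
 \le\Bigl(\frac{C_0(T\Lambda)^\delta}{\mf(I)}\Bigr)^{C_0\Lambda}\mathcal I
\end{equation}
whenever $\Lambda\ge K$ and $I$ is a compact interval with $\mf(I)>0$ all of
whose points $t_0$ satisfy \eqref{eq-window}. Then
\[
 \norm{u(T)}_2\le\exp\bigl(CK(\log(2+TK))^\delta+\omega T\bigr)\,\mathcal I,
 \qquad C=C(C_0,\kappa,m).
\]
\end{proposition}
\begin{proof}
\noindent\emph{Step 1. We choose an interval.}

We may assume $u(T)\ne0$. Let $g(t)=\e^{-\omega t}\norm{u(t)}_2$. Choose
$T\ge t_1>t_2>\cdots$ with $\mf((0,t_k))=m/k$, and put $I_k=[t_{k+1},t_k]$.
Then $\mf(I_k)=m/(k(k+1))$, so $|I_{k+1}|\ge c_1Tk^{-p}$ with $p=2/\kappa$. Set
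\[
 \Lambda_k=K+\frac{k^p}{c_1T}.
\]
Since $0<g(T)\le g\le g(0)$, there is a first odd $k$ such that
$g(t_{k+2})\le\e^{\Lambda_k}g(t_k)$. The inequality fails at the earlier odd
indices, and therefore
\begin{equation}\label{eq-tel-gain}
 g(T)\le\exp\Bigl(-\sum_{j<k,\ j\text{ odd}}\Lambda_j\Bigr)g(t_k)
 \le\e^{-c(k-1)\Lambda_k}g(t_k).
\end{equation}

\noindent\emph{Step 2. We observe on that interval.}

If $t_0\in I_k$, then $t_0-\Lambda_k^{-1}\ge t_{k+2}$. By \eqref{eq-energy},
condition \eqref{eq-window} holds at $t_0$ with $\Lambda=\Lambda_k$, and
$\norm{u(t_0)}_2\ge g(t_k)$. Write $\Gamma=(2+TK)^\delta$. From
\eqref{eq-tel-hyp} and \eqref{eq-tel-gain} we get
\[
 g(T)\le\exp\bigl(\Lambda_k[C\log(2k\Gamma)-c(k-1)]\bigr)\,\mathcal I.
\]
The bracket is negative unless $k\le C\log(2\Gamma)$. In that range the bracket
is at most $C\log(2\Gamma)$. Moreover $k^p\le CTK$ there, because $TK\ge1$, and
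so $\Lambda_k\le CK$. The proposition follows.
\end{proof}

\subsection{Observability on bounded domains}

\begin{proof}[Proof of Theorems~\ref{thm-main}--\ref{thm-boundary} from Theorem~\ref{thm-sublevel}]
We begin with Theorem~\ref{thm-cost}(i). By \eqref{eq-energy}, condition
\eqref{eq-window} holds with $t_0=t$ and $\Lambda=\Lambda_{s,t}$. We apply
\eqref{eq-sublevel} to the type I measure $\nu\otimes\delta_t$, and choose
$\alpha$ so that the right side equals $m/2$. Then
\[
 \int|u(t)|\dd\nu\ge\frac m2\Bigl(\frac m{2C}\Bigr)^{\Lambda/\beta}\norm{u(t)}_2,
\]
which gives \eqref{eq-one-time}.

For the other statements, let $\mf$ be the time marginal of $\mu$ and let
$\mathcal I=\int\Ob u\dd\mu$. In Theorem~\ref{thm-cost}(ii) we take
$\mathrm d\mu=T^{-1}\mathrm d\nu_t\dd t$. Since $\overline\Omega$ is covered by
$Cr^{-n}$ balls of radius $r$, we have $\mf(I)\le C(|I|/T)^\kappa$. Here
$\kappa=d-n$ in Theorem~\ref{thm-main}, $\kappa=1$ in Theorem~\ref{thm-cost},
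and $\kappa=(d-n)/2$ in Theorem~\ref{thm-boundary}.

Let $I$ and $\Lambda$ be as in Proposition~\ref{prop-telescoping}. We claim that
\begin{equation}\label{eq-sublevel-I}
 \mu\bigl\{(x,t):t\in I,\ \Ob u\le\e^{-\alpha\Lambda}\min_I\norm u_2\bigr\}
 \le C(T\Lambda)^\delta\e^{-\beta\alpha},
\end{equation}
with $\delta=0$ in Theorem~\ref{thm-cost} and $\delta=1$ otherwise. In the first
case we apply \eqref{eq-sublevel} on each time slice and integrate. In the other
two cases $\mu$ is of type II or III, because $\Lambda\ge1/T$, and we cover $I$
by at most $CT\Lambda$ intervals $[t_0-c/\Lambda,t_0]$ with $t_0\in I$.

Choosing $\alpha$ so that the right side of \eqref{eq-sublevel-I} equals
$\mf(I)/2$ gives \eqref{eq-tel-hyp}. Proposition~\ref{prop-telescoping} now
yields the three observability inequalities; factors $T^{-1}\le\e^K$ are
absorbed in the cost.

The last assertion of Theorem~\ref{thm-main} follows from Frostman's lemma,
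applied to the set $\{(x,t/T):(x,t)\in D\}$. For the last assertion of
Theorem~\ref{thm-cost}, take $\mathrm d\nu_t=c\mathbf1_D(x,t)\dd x$ and $d=n$.
For that of Theorem~\ref{thm-boundary}, take
$\mathrm d\mu=cT^{-1}\mathbf1_D\dd S\dd t$ and $d=n+1$, and note that
$|u|+|\nabla u|=|\partial_{\mathbf n}u|$ on $\partial\Omega$.
\end{proof}

\section{Gaussian frequency for Lipschitz coefficients}\label{sec-frequency}

From here to the end of Subsection~\ref{subsec-recursion}, $A$ is a real
symmetric matrix function on $\R^{n+1}$ with
\begin{equation}\label{eq-A-local}
 |A-\Id|\le\eta_0,\qquad
 |A(x,t)-A(y,s)|\le\eta_0\bigl(|x-y|+|t-s|^{1/2}\bigr),
\end{equation}
and $\Pcal=\partial_t-A:\nabla^2$. The small constants $\eta_0$ and $\rho_0$
depend only on $n$, and so do $C$ and $c$ unless we say otherwise. The local
form of Theorem~\ref{thm-sublevel} is the following.

\begin{theorem}[Local sublevel-set estimate]\label{thm-local}
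Let $\Lambda\ge1$ and let $u\in W^{2,1}_p(B_4\times(-\Lambda^{-1},0))$ for all
$p<\infty$. Assume that
\begin{equation}\label{eq-local-hyp}
 |\Pcal u|\le\Lambda^{3/2}|u|+\Lambda^{1/2}|\nabla u|,\qquad
 |u|+|\nabla u|\le1,\qquad \norm{u(0)}_{L^2(B_{\rho_0})}\ge\e^{-\Lambda}.
\end{equation}
Put $\sigma_0=\rho_0^2/\Lambda$. If $\mu$ is of type \textup I, \textup{II} or
\textup{III} with $t_0=0$, then
\[
 \mu\bigl\{(x,t)\in B_{\rho_0}\times[-\sigma_0/2,0]:
 \Ob u\le\e^{-\alpha\Lambda}\bigr\}\le C\e^{-\beta\alpha}\qquad(\alpha\ge0),
\]
where $C,\beta>0$ depend only on $n$ and $d$.
\end{theorem}

We shall use the interior $W^{2,1}_p$ estimates \cite[Chapter VII]{Lie}, which
hold up to the final time, and the following consequence. If $\varrho\le1$ and
$|\Pcal u|\le\varrho^{-2}|u|+\varrho^{-1}|\nabla u|$ in
$\mathcal Z=B_\varrho(x)\times(t-\varrho^2,t]$, then
\begin{equation}\label{eq-interior}
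 |u(x,t)|+\varrho|\nabla u(x,t)|\le C\varrho^{-(n+2)/2}\norm u_{L^2(\mathcal Z)}.
\end{equation}

\subsection{Almost monotonicity}

Let $F\in W^{2,1}_2$ be defined on a time slab, have bounded spatial support,
and satisfy
\begin{equation}\label{eq-F}
 |\Pcal F|\le\Lambda^{3/2}|F|+\Lambda^{1/2}|\nabla F|+G.
\end{equation}
Let $X\in\R^{n+1}$ and $0<\sigma\le1$ be such that $t_X-\sigma$ lies in the slab.
We call $X$ the \emph{vertex}; it may lie in the future of the slab. With
$J=A(X)^{1/2}$, put
\[
 \begin{gathered}
 w(z)=\e^{-|z|^2/8}F(x_X+\sqrt\sigma Jz,t_X-\sigma),\qquad
 A_0(z)=J^{-1}A(x_X+\sqrt\sigma Jz,t_X)J^{-1},\\
 E=A_0-\Id,\qquad W=\tfrac1{16}(\Id-E)z\cdot z,\qquad
 S=-\diver(A_0\nabla)+W.
 \end{gathered}
\]
The Gaussian mass and the frequency are
\[
 H(X,\sigma)=\norm w_2,\qquad
 N(X,\sigma)=\frac{\langle Sw,w\rangle}{\norm w_2^2}.
\]
We write $H_G$ for the mass of $G$, defined in the same way. A prime denotes
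differentiation in $\ell=\log\sigma$ with the vertex fixed. By \eqref{eq-A-local},
\begin{equation}\label{eq-E}
 |E|\le C\eta_0\min\{1,\sqrt\sigma|z|\},\qquad
 |\nabla E|\le C\eta_0\sqrt\sigma,\qquad |E'|\le C\eta_0\sqrt\sigma|z|.
\end{equation}
Hence $S$ is a small perturbation of the harmonic oscillator $-\Delta+|z|^2/16$.
For small $\eta_0$ it inherits the estimates
\begin{gather}
 \norm w_2^2+\norm{\nabla w}_2^2+\norm{zw}_2^2\le CNH^2,\label{eq-moment}\\
 \norm{\nabla^2w}_2+\norm{(1+|z|)\nabla w}_2+\norm{(1+|z|^2)w}_2
 \le C\norm{Sw}_2.\label{eq-elliptic}
\end{gather}

\begin{lemma}\label{lem-frequency}
Let $1\le\lambda\le\Lambda$, and put
\[
 \epsilon=\Lambda\sqrt{\sigma/\lambda},\qquad \gamma=\sigma H_G/H.
\]
Where $H>0$ and $\epsilon\le1$, the functions $H$ and $N$ are locally absolutely
continuous in $\ell$, and almost everywhere
\begin{align}
 |(\log H)'-N|&\le C(1+\epsilon\lambda+\epsilon N)+\gamma,\label{eq-F1}\\
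 N'&\ge-C\epsilon\lambda-C\gamma^2\qquad\text{if }N\le3\lambda.\label{eq-F2}
\end{align}
\end{lemma}
\begin{proof}
\noindent\emph{Step 1. We derive the equation for $w$.}

Define $A_1$ like $A_0$, but with $A$ evaluated at time $t_X-\sigma$. Then
$|A_1-A_0|+|\nabla(A_1-A_0)|\le C\eta_0\sqrt\sigma$. The chain rule gives
\begin{equation}\label{eq-w}
 w'=\bigl(S-\tfrac n4\bigr)w-Z\cdot\nabla w+g,\qquad Z=\tfrac12Ez,
\end{equation}
where
\[
 g=(\diver A_0)\cdot\nabla w-\tfrac14(\tr E)w
 -\e^{-|z|^2/8}\bigl[(A_1-A_0):\nabla^2(\e^{|z|^2/8}w)+\sigma\Pcal F\bigr].
\]
The coefficients of $S$ are locally Lipschitz in $(z,\ell)$. Absolute continuity
and the differentiation formulas below therefore follow by approximating $w$ in
$W^{2,1}_2$ by smooth functions.

We normalize $H=1$ at the scale under consideration and set
$V=\norm{(S-N)w}_2^2$, so that $\norm{Sw}_2^2=N^2+V$. By \eqref{eq-F}--\eqref{eq-elliptic},
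\begin{equation}\label{eq-g}
 \begin{aligned}
 \norm g_2&\le C\eta_0\sqrt\sigma(N+\sqrt V)+\sigma\Lambda^{3/2}
        +C\sqrt{\sigma\Lambda N}+\gamma,\\
 |\langle g,w\rangle|&\le C\sqrt\sigma N+\sigma\Lambda^{3/2}
        +C\sqrt{\sigma\Lambda N}+\gamma.
 \end{aligned}
\end{equation}
In the second line we integrated the term containing $\nabla^2w$ by parts once.

\noindent\emph{Step 2. We differentiate the mass.}

By \eqref{eq-w},
\[
 (\log H)'=N-\tfrac n4+\tfrac12\langle(\diver Z)w,w\rangle+\langle g,w\rangle.
\]
We have $|\nabla Z|\le C\sqrt\sigma|z|$, and the definition of $\epsilon$ gives
\begin{equation}\label{eq-scales}
 \sigma\le\sigma\lambda\le\sigma\Lambda\le\epsilon^2,\qquad
 \sigma\Lambda^{3/2}\le\epsilon^2\sqrt\lambda.
\end{equation}
Thus \eqref{eq-F1} follows from \eqref{eq-moment} and \eqref{eq-g}.

\noindent\emph{Step 3. We differentiate the frequency.}

Since $\langle(S-N)w,w\rangle=0$,
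\[
 N'=\langle S'w,w\rangle+2V-2\langle(S-N)w,Z\cdot\nabla w\rangle
      +2\langle(S-N)w,g\rangle.
\]
Integration by parts, with summation over repeated indices, gives
\[
 \begin{aligned}
 \langle(S-N)w,Z\cdot\nabla w\rangle=\operatorname{Re}\int\Bigl[
 &A_0^{ij}\partial_jZ^k\,\partial_iw\,\partial_k\bar w
 -\tfrac12\partial_k(Z^kA_0^{ij})\,\partial_iw\,\partial_j\bar w\\
 &-\tfrac12\partial_k\bigl(Z^k(W-N)\bigr)|w|^2\Bigr].
 \end{aligned}
\]
By \eqref{eq-E}, both this expression and $\langle S'w,w\rangle$ are bounded in
absolute value by
\[
 C\sqrt\sigma\int|z|\bigl(|\nabla w|^2+|z|^2|w|^2+N|w|^2\bigr)
 \le C\sqrt{\sigma N}\,(N+\sqrt V).
\]
The last step uses Cauchy--Schwarz, \eqref{eq-moment} and \eqref{eq-elliptic}.
Next, $2|\langle(S-N)w,g\rangle|\le V+\norm g_2^2$. For small $\eta_0$, Young's
inequality and \eqref{eq-g} let us absorb every term containing $V$. This leaves
\[
 N'\ge-C\bigl(\sqrt\sigma N^{3/2}+\sigma N^2+\sigma^2\Lambda^3
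      +\sigma\Lambda N+\gamma^2\bigr).
\]
For $N\le3\lambda$, this and \eqref{eq-scales} give \eqref{eq-F2}.
\end{proof}

\begin{lemma}[Change of vertex]\label{lem-vertex}
Let $\lambda\ge1$, $\lambda\sigma\le1$ and $0\le\rho\le1/2$. Suppose that
\begin{equation}\label{eq-close}
 t_X-\sigma=t_Y-\tilde\sigma,\qquad |x_X-x_Y|\le\rho\sqrt{\lambda\sigma},\qquad
 |\sigma-\tilde\sigma|\le\rho\sigma,
\end{equation}
and that $N(X,\sigma)$ and $N(Y,\tilde\sigma)$ are at most $\lambda$. Then
\[
 |\log H(X,\sigma)-\log H(Y,\tilde\sigma)|\le C(\rho+\sqrt{\lambda\sigma})\lambda.
\]
\end{lemma}
\begin{proof}
We have $H(X,\sigma)^2=\int|F(y,t_X-\sigma)|^2\e^{-\Phi_X(y)}\dd y$, where
\[
 \Phi_X(y)=\frac{A(X)^{-1}(y-x_X)\cdot(y-x_X)}{4\sigma}
           +\frac12\log\det(\sigma A(X)).
\]
Define $\Phi_Y$ likewise. Since $|A(X)-A(Y)|\le\sqrt{\lambda\sigma}$,
\[
 |\Phi_X-\Phi_Y|\le C(\rho+\sqrt{\lambda\sigma})
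        \bigl(\lambda+|y-x_X|^2/\sigma\bigr).
\]
The last factor is comparable to $\lambda+|y-x_Y|^2/\tilde\sigma$. By
\eqref{eq-moment}, its mean is at most $C\lambda$ under each of the probability
measures proportional to $|F|^2\e^{-\Phi_X}\dd y$ and $|F|^2\e^{-\Phi_Y}\dd y$.
Jensen's inequality for these two measures gives the two sides of the estimate.
\end{proof}

\subsection{The initial frequency bound}

Let $u$ satisfy \eqref{eq-local-hyp}. From now on $F=\chi u$, where
$\chi\in C_c^\infty(B_3)$, $0\le\chi\le1$ and $\chi=1$ on $B_2$. Then \eqref{eq-F}
holds with $G=C\Lambda^{1/2}\mathbf1_{B_3\setminus B_2}$. We call a pair
$(X,\sigma)$ with $\sigma>0$ \emph{allowed} if
\[
 |x_X|\le2\rho_0,\qquad |t_X|\le\sigma_0,\qquad t_X\le\sigma\le2\sigma_0.
\]
The next proof follows the scheme of \cite[Section 2]{EFV}.

\begin{proposition}\label{prop-initial}
If $\rho_0$ is small enough, there is $C_*=C_*(n)\ge1$ such that, with
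$\Lambda_*=C_*\Lambda$, every allowed pair satisfies
\[
 N\le\Lambda_*,\qquad H_G\le H,\qquad
 H\ge\bigl(\sigma/(4\sigma_0)\bigr)^{C\Lambda}.
\]
\end{proposition}
\begin{proof}
The constants in this proof do not depend on $\rho_0$. Let $|x_X|\le2\rho_0$ and
$\sigma\le6\sigma_0$. On the support of $G$ we have $|z|\ge0.9/\sqrt\sigma$, and
also $\Lambda\le1/\sigma$. For small $\rho_0$ it follows that
\begin{equation}\label{eq-HG}
 H_G\le\e^{-1/(25\sigma)}\le\e^{-\Lambda/(150\rho_0^2)}.
\end{equation}
Estimate \eqref{eq-F1}, with $\lambda=\Lambda$ and $\epsilon\le3\rho_0$, gives
\begin{equation}\label{eq-H-up}
 (\log H)'\ge N/2-C\Lambda\qquad\text{as long as }H_G\le H.
\end{equation}

\noindent\emph{Step 1. We bound the mass from below at the largest scales.}

Take the vertex $X_0=(0,\sigma_0)$. The last condition in \eqref{eq-local-hyp}
gives $H(X_0,\sigma_0)\ge\e^{-C\Lambda}$. If $\rho_0$ is small, then
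\eqref{eq-HG}, \eqref{eq-H-up} and continuity give $H(X_0,\sigma)\ge\e^{-C\Lambda}$
for $\sigma_0\le\sigma\le6\sigma_0$. Since $|F|\le1$, at least half of this
squared mass comes from a region $|z|^2\le C\Lambda$. Hence
\[
 \sigma_0^{-n/2}\int_{|y|\le C\rho_0}|F(y,t)|^2\dd y\ge\e^{-C\Lambda}
 \qquad(-5\sigma_0\le t\le0).
\]
Now let $|x_X|\le2\rho_0$ and $|t_X|\le\sigma_0$. The last estimate implies
$\e^{-C\Lambda}\le H(X,\sigma)\le C$ for $2\sigma_0\le\sigma\le4\sigma_0$.
Integrating \eqref{eq-H-up} over these scales, we find
$\sigma_1\in[2\sigma_0,4\sigma_0]$ with $N(X,\sigma_1)\le C_*\Lambda/2$. This
defines $C_*$.

\noindent\emph{Step 2. We pass to smaller scales.}

We decrease $\sigma$ from $\sigma_1$, and use Lemma~\ref{lem-frequency} with both
$\lambda$ and $\Lambda$ replaced by $\Lambda_*$. Then
$\epsilon=\sqrt{\Lambda_*\sigma}\le C\rho_0$. As long as $N\le\Lambda_*$ and
$H_G\le H$, we have $\gamma\le\sigma\le\epsilon$. Since $\epsilon'=\epsilon/2$,
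integration gives
\[
 N\le\Lambda_*/2+C\rho_0\Lambda_*,\qquad
 H\ge\e^{-C\Lambda}\bigl(\sigma/(4\sigma_0)\bigr)^{C\Lambda}
  \ge\e^{-C\rho_0^2/\sigma}.
\]
For small $\rho_0$ these bounds and \eqref{eq-HG} give $N<\Lambda_*$ and $H_G<H$.
By continuity they hold at all allowed scales. There $\sigma/(4\sigma_0)\le1/2$,
so the factor $\e^{-C\Lambda}$ can be absorbed in the power.
\end{proof}

\section{Frequency reduction and the sublevel-set estimate}\label{sec-reduction-frequency}

\subsection{A codimension-two lemma}

The lemma in this subsection describes the limit of infinite frequency. Its
variables are $(y,s)\in\R^n\times\R$. For $Y=(x_Y,s_Y)$ and $s<s_Y$, let
\[
 \varphi_{Y,q}(y,s)=q\log(s_Y-s)+\frac{|y-x_Y|^2}{8(s_Y-s)},\qquad
 \varphi_Y=\varphi_{Y,1}.
\]

\begin{lemma}\label{lem-geometry}
Let $\Sigma\subset\R^{n+1}$ be compact and nonempty, and let
$\psi:\{s<s_0\}\to[-\infty,\infty)$ be upper semicontinuous. Assume that for some
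$C_0$ and every $Y\in\R^{n+1}$ the following hold in the half-space
$\{s<\min(s_0,s_Y)\}$.
\begin{itemize}
\item[(a)] If $Y\in\Sigma$, then $\psi\le\varphi_Y$.
\item[(b)] For every $s$ there is $y$ with $|y-x_Y|\le C_0\sqrt{s_Y-s}$ and
$\psi(y,s)\ge\varphi_Y(y,s)$.
\item[(c)] If $1\le q\le2$ and $U$ is open with compact closure in the
half-space, then the maximum of $\psi-\varphi_{Y,q}$ over $\overline U$ is
attained on $\partial U$.
\end{itemize}
Then $\dim\Sigma\le n-1$.
\end{lemma}
\begin{proof}
Let $\Sigma_x$ be the projection of $\Sigma$ to $\R^n$, and let $\mathcal V$ be
its affine span. If $\dim\mathcal V\le n-2$, the conclusion follows from
$\Sigma\subset\mathcal V\times\R$. For a finitely supported probability measure
$\pi$ on $\Sigma$, write $(\bar x(\pi),\bar s(\pi))$ for its mean and
$\var\pi=\int|x-\bar x(\pi)|^2\dd\pi$. Fix such a measure $\pi_0$ with
$\bar x(\pi_0)$ in the relative interior of the convex hull of $\Sigma_x$. The
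hypotheses are invariant under translations of $\R^{n+1}$.

\noindent\emph{Step 1. We expand the weights in the distant past.}

For large $\tau$, put
\[
 \D(z,\tau)=\tau\,(\psi-\varphi_0)(\sqrt\tau z,-\tau).
\]
Uniformly for bounded $z$ and $Y$, Taylor's formula gives
\[
 \tau\,(\varphi_Y-\varphi_0)(\sqrt\tau z,-\tau)
 =-\frac{\sqrt\tau}4\,x_Y\cdot z+\frac{|x_Y|^2+s_Y(8-|z|^2)}8+O(\tau^{-1/2}).
\]
If $\bar x(\pi)=0$, then averaging (a) over $\pi$ yields
\begin{equation}\label{eq-D1}
 8\D(z,\tau)\le\var\pi+\bar s(\pi)(8-|z|^2)+o(1).
\end{equation}
Suppose that $0$ is in the relative interior of the convex hull of $\Sigma_x$,
and let $P$ be the orthogonal projection onto $\mathcal V$. For each $z$ there is
$Y\in\Sigma$ with $x_Y\cdot z\ge c|Pz|$. So (a) also yields
\begin{equation}\label{eq-D2}
 \D(z,\tau)\le C-c\sqrt\tau\,|Pz|.
\end{equation}
Both estimates are uniform for bounded $z$ as $\tau\to\infty$, with constants
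depending on $\Sigma$ and on the origin.

\noindent\emph{Step 2. We exclude $\dim\mathcal V=n$.}

Suppose $\mathcal V=\R^n$. Translate so that $\bar x(\pi_0)=0$ and
$\bar s(\pi_0)=-1-\var\pi_0$. By (b) with $Y=0$, for each large $\tau$ there is
$z$ with $|z|\le C_0$ and $\D(z,\tau)\ge0$. By \eqref{eq-D2}, $z\to0$ as
$\tau\to\infty$. Then \eqref{eq-D1} gives $0\le-8-7\var\pi_0$, which is false.

\noindent\emph{Step 3. We bound the thickness in time when $\dim\mathcal V=n-1$.}

We claim that
\begin{equation}\label{eq-thickness}
 \bar x(\pi_+)=\bar x(\pi_-)\quad\Longrightarrow\quad
 |\bar s(\pi_+)-\bar s(\pi_-)|\le200\max\{\var\pi_+,\var\pi_-\}.
\end{equation}
Suppose this fails. It still fails after both measures are mixed with the same
small proportion of $\pi_0$. Their common spatial mean is then a relative
interior point. After a translation, and an exchange of the measures if
necessary, we have $\bar x(\pi_\pm)=0$, $\bar s(\pi_\pm)=\pm h$ and
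$\var\pi_\pm\le h/100$ for some $h>0$. Thus \eqref{eq-D2} holds, and
\eqref{eq-D1} gives
\begin{equation}\label{eq-D3}
 \D(z,\tau)\le\frac h8\Bigl(\frac1{100}-\bigl||z|^2-8\bigr|\Bigr)+o(1).
\end{equation}

Let $\tau_1$ be large; below, $o(1)$ refers to $\tau_1\to\infty$. By (b), there is
$z_1$ with $|z_1|\le C_0$ and $\D(z_1,\tau_1)\ge0$. Let $\mathbf v$ be a unit
normal to $\mathcal V$ with $\mathbf v\cdot z_1\ge0$, and put
$\zeta(z)=\mathbf v\cdot z-\sqrt8$. By \eqref{eq-D2} and \eqref{eq-D3},
$|Pz_1|=o(1)$ and $|\zeta(z_1)|\le1/100$. We test (c) with
\[
 \begin{gathered}
 Y=\Bigl(-\frac{h\,\mathbf v}{5\sqrt{\tau_1}},0\Bigr),\qquad
 q=1+\frac{\sqrt8\,h}{40\tau_1},\\
 U=\bigl\{(\sqrt\tau z,-\tau):|z-\sqrt8\,\mathbf v|<1,\ |\ell|<1\bigr\},
 \qquad \ell=\log(\tau/\tau_1).
 \end{gathered}
\]
Up to an additive constant, $\tau_1h^{-1}(\psi-\varphi_{Y,q})$ equals, on $\overline U$,
\[
 \Psi=\frac{\e^{-\ell}}h\,\D(z,\tau)-\frac{\zeta\,\e^{-\ell/2}}{20}
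 -\frac{\sqrt8}{20}\Bigl(\e^{-\ell/2}-1+\frac\ell2\Bigr)+o(1).
\]
At the interior point $z=z_1$, $\ell=0$, we have $\Psi\ge-1/2000-o(1)$.

Where $|Pz|\ge\tau_1^{-1/4}$, estimate \eqref{eq-D2} gives $\Psi\le-1$. In the rest
of $\overline U$ we have $\bigl||z|^2-8\bigr|\ge4|\zeta|-o(1)$, so \eqref{eq-D3} gives
\[
 \Psi\le\frac1{200}-\frac{|\zeta|}{10}
 -\frac{\sqrt8}{20}\Bigl(\e^{-\ell/2}-1+\frac\ell2\Bigr)+o(1).
\]
The expression in parentheses is nonnegative, and it exceeds $1/10$ when
$|\ell|=1$. On the corresponding part of $\partial U$, either $|\ell|=1$ or
$|\zeta|=1-o(1)$. Hence $\Psi\le-1/200$ on all of $\partial U$ when $\tau_1$ is
large. This contradicts (c) and proves \eqref{eq-thickness}.

\noindent\emph{Step 4. We count balls.}

Let $\dim\mathcal V=n-1$, and let $\mathcal K$ be the convex hull of the part of
$\Sigma$ in a closed ball of radius $\rho<1$. It lies in the $n$-dimensional space
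$\mathcal V\times\R$. By \eqref{eq-thickness}, every segment in $\mathcal K$
parallel to the time axis has length at most $200\rho^2$. So the inradius of
$\mathcal K$ in $\mathcal V\times\R$ is at most $100\rho^2$. By John's ellipsoid
theorem, $\mathcal K$ lies within $C\rho^2$ of an affine subspace of dimension
$n-1$. It is therefore covered by $C\rho^{1-n}$ balls of radius $\rho^2$.

Iterating this with $\rho_j=2^{-2^j}$, we cover $\Sigma$ by
$C_\Sigma C^j\rho_j^{1-n}$ balls of radius $\rho_j$. Since $C^j$ is a power of
$\log_2(1/\rho_j)$, we obtain $\dim\Sigma\le n-1$.
\end{proof}

\subsection{Frequency reduction outside a thin set}

We return to the setting of Proposition~\ref{prop-initial}. Define the boxes
\[
 Q(X,r,\lambda)=\{(x,t):|x-x_X|\le r,\ |t-t_X|\le r^2/\lambda\}.
\]
For $Q=Q(X,r,\lambda)$, let $Q^-=Q\cap\{t\le0\}$ and $\hf(Q)=H(X,r^2/\lambda)$. The
\emph{normalized coordinates} $(y,s)$ of $Q$ are given by $x=x_X+ry$ and
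$t=t_X+r^2s/\lambda$.

Let $R\ge10$ and $0<\eta\le R^{-4}$. We call $Q(X,r,\lambda)$ \emph{admissible} if
\[
 t_X\le0,\qquad 1\le\lambda\le\Lambda_*,\qquad r\Lambda_*/\lambda\le\eta,
\]
and if every pair $(Y,\sigma)$ with $Y\in Q(X,Rr,\lambda)$, $\sigma>0$ and
$t_Y\le\sigma\le R^2r^2/\lambda$ is allowed and satisfies $N(Y,\sigma)\le\lambda$.

For these pairs we apply Lemma~\ref{lem-frequency} with $\Lambda_*$ in place of
$\Lambda$. We have $\gamma\le\sigma\le\epsilon$ and
$\sqrt{\lambda\sigma}\le\epsilon\le R^{-2}$. Lemmas~\ref{lem-frequency} and
\ref{lem-vertex} thus give
\begin{gather}
 N(Y,\tilde\sigma)\le N(Y,\sigma)+CR^{-2}\lambda\qquad(\tilde\sigma\le\sigma),
       \label{eq-mono}\\
 |(\log H)'-N|\le C(1+R^{-2}\lambda),\label{eq-slope}\\
 |\log H(Y,\sigma)-\log H(\tilde Y,\tilde\sigma)|\le C(\rho+R^{-2})\lambda.
       \label{eq-compare}
\end{gather}
The last estimate holds for any two such pairs related as in \eqref{eq-close}.

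\begin{proposition}[Frequency reduction]\label{prop-large}
Let $d_0>n-1$ and $\theta>0$, and let $R$ be sufficiently large in terms of
$n,d_0,\theta$. Let $Q=Q(X,r,\lambda)$ be admissible with $\lambda\ge R^2$, and put
\[
 \Sigma(Q)=\{Y\in Q^-:N(Y,r^2/\lambda)\ge(1-R^{-1})\lambda\}.
\]

\textup{(i)} In normalized coordinates, $\Sigma(Q)$ is covered by Euclidean balls
with radii $\rho_i\in[R^{-1},1/2]$ and $\sum\rho_i^{d_0}\le\theta$.

\textup{(ii)} If $Y\in Q^-\setminus\Sigma(Q)$, then $Q(Y,R^{-4}r,\tilde\lambda)$ is
admissible, where $\tilde\lambda=(1-(2R)^{-1})\lambda$.
\end{proposition}
\begin{proof}
\noindent\emph{Step 1. We prove \textup{(ii)}.}

Let $\sigma_1=r^2/\lambda$ and $\lambda_1=(1-R^{-1}+CR^{-2})\lambda$, where $C$ may
increase during this step. By \eqref{eq-mono}, \eqref{eq-slope} and $\lambda\ge R^2$,
\[
 \log H(Y,\sigma_1)-\log H(Y,\sigma_1/2)\le\lambda_1\log2.
\]
Let $\tilde Y\in Q(Y,R^{-3}r,\tilde\lambda)$. By \eqref{eq-compare} with
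$\rho=CR^{-3}$, the same bound holds for the increment of $\log H(\tilde Y,\cdot)$
between the same two time slices. For the vertex $\tilde Y$, the corresponding
interval of $\ell$ has length $\log2+O(R^{-6})$. By \eqref{eq-slope},
$N(\tilde Y,\sigma)\le\lambda_1$ for some $\sigma\in[\sigma_1/3,2\sigma_1]$. By
\eqref{eq-mono}, this bound extends to all $\sigma\le\sigma_1/3$. For large $R$ we
have $\lambda_1\le\tilde\lambda$. The other conditions for admissibility are
inherited from $Q$.

\noindent\emph{Step 2. We construct a limit.}

Suppose that (i) fails along a sequence $R_k\to\infty$, for data
$A_k,\Lambda_k,u_k$ and boxes $Q(X_k,r_k,\lambda_k)$. Then $r_k\to0$ and
$\lambda_k\to\infty$. We use the coordinates
\[
 x=x_{X_k}+r_kA_k(X_k)^{1/2}y,\qquad t=t_{X_k}+r_k^2s/\lambda_k.
\]
They distort the normalized distances by a factor of at most $2$. Let $\Sigma_k$
be the exceptional sets in these coordinates. They are nonempty, and we may assume
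that their closures converge in the Hausdorff distance to a compact set
$\Sigma\subset\{|s|\le1\}$.

It suffices to show that $\dim\Sigma\le n-1$. Indeed, $\Sigma$ is then covered by
finitely many open balls with $\sum\rho_i^{d_0}$ as small as we please. For large
$k$ these balls cover $\Sigma_k$ and have radii at least $R_k^{-1}$, which is a
contradiction.

Let $v_k$ be $F_k$ in the new coordinates, multiplied by a constant chosen below.
Let $H_k(Y,s)$ be its Gaussian mass at time $s$ with vertex $Y$. For $Y$ and $s<s_Y$
in compact sets, \eqref{eq-A-local} gives
\begin{equation}\label{eq-Hk}
 H_k(Y,s)=\lambda_k^{O(1)}\norm{v_k(y,s)
 \exp\Bigl(-\lambda_k(1+o(1))\frac{|y-x_Y|^2}{8(s_Y-s)}\Bigr)}_{L^2(\mathrm dy)}.
\end{equation}
Put $\phi_k(Y,s)=\lambda_k^{-1}\log H_k(Y,s)-\log(s_Y-s)$. We fix
$Y_k^0\in\Sigma_k$ and normalize $v_k$ by $\phi_k(Y_k^0,-2)=0$. On $\{s<-2\}$ we take
the upper relaxed limit, as in \cite{BP},
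\[
 \psi(Z)=\lim_{\rho\to0}\limsup_{k\to\infty}
 \lambda_k^{-1}\log\norm{v_k}_{L^2(\mathbb B_\rho(Z))},
\]
where $\mathbb B_\rho(Z)$ is a ball in $\R^{n+1}$. This function is upper
semicontinuous. On compact sets the cutoff $\chi$ equals one for large $k$. So we
may apply \eqref{eq-interior} with $\varrho=r_k/\lambda_k\le1/\Lambda_k$, which loses
only a power of $\lambda_k$. It follows that $\psi$ is unchanged if the $L^2$ norm is
replaced by the supremum of $|v_k|$, or of $|v_k|+|\nabla v_k|$.

\noindent\emph{Step 3. We verify \textup{(a)} and \textup{(b)} of Lemma~\ref{lem-geometry}.}

Let $Y$ stay in a bounded set, and fix $\tilde s<s<\min(-2,s_Y)$. By
\eqref{eq-slope} and $N\le\lambda_k$,
\[
 \phi_k(Y,s)\ge\phi_k(Y,\tilde s)-o(1).
\]
If $Y\in\Sigma_k$, then \eqref{eq-mono} gives $N=(1-o(1))\lambda_k$ at all scales with
$1\le s_Y-s\le R_k^2$. In that case $\phi_k(Y,s)=\phi_k(Y,\tilde s)+o(1)$, and in
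particular $\phi_k(Y_k^0,\tilde s)=o(1)$. For large $|\tilde s|$, estimate
\eqref{eq-compare} gives
\[
 |\phi_k(Y,\tilde s)-\phi_k(Y_k^0,\tilde s)|\le C_Y|\tilde s|^{-1/2}+o(1),
\]
with $C_Y$ locally bounded in $Y$. We let $k\to\infty$ and then $\tilde s\to-\infty$.
This shows that $\liminf\phi_k(Y,s)\ge0$ for every $Y$. It also shows that
$\phi_k(Y_k,s)\to0$ locally uniformly in $s$ whenever $Y_k\in\Sigma_k$.

The second fact and \eqref{eq-Hk} give (a); in particular $\psi<\infty$. By
\eqref{eq-moment}, at least half of $H_k(Y,s)^2$ comes from a ball
$|y-x_Y|\le C_0\sqrt{s_Y-s}$. The first fact thus provides points $y_k$ in this ball
with $\lambda_k^{-1}\log|v_k(y_k,s)|\ge\varphi_Y(y_k,s)-o(1)$. Any limit point of
$(y_k)$ satisfies (b).

\noindent\emph{Step 4. We verify the maximum principle \textup{(c)}.}

Suppose that (c) fails for $\Psi=\psi-\varphi_{Y,q}$. Then there are $Z\in U$,
$m\in\R$ and $\delta>0$ with
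\[
 \max_{\partial U}\Psi<m,\qquad \Psi(Z)>m+2\delta.
\]
Choose $\tilde\chi\in C_c^\infty(U)$, with values in $[0,1]$, equal to one near the
compact set $\overline U\cap\{\Psi\ge m\}$. In the original variables,
$\tilde\chi v_k$ satisfies \eqref{eq-F} with a source $G$ that is supported where
$\tilde\chi$ is not locally constant. Since $\sigma\le C_Ur_k^2/\lambda_k$ and
$r_k\Lambda_k/\lambda_k\le1$, we may take
$\sigma G\le C_{\tilde\chi}(|v_k|+|\nabla_yv_k|)$ there.

For the rest of this step, $H$ and $N$ refer to $\tilde\chi v_k$ and the vertex $Y$.
Put $\ell=\log(s_Y-s)$ and
\[
 h_k(\ell)=\lambda_k^{-1}\log H-q\ell.
\]
The maximum of $\Psi$ on the support of $G$ is less than $m$. Hence, for large $k$,
$\lambda_k^{-1}\log(\sigma H_G)-q\ell\le m$ for all $\ell$. So $\gamma\le1$ wherever
$h_k\ge m$. Along a subsequence, $h_k$ has a maximum point $\ell_k$ with
$h_k(\ell_k)\ge m+\delta$.

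We apply Lemma~\ref{lem-frequency} with $\lambda=\lambda_k$; here $\epsilon=o(1)$. At
$\ell_k$ we must have $N\le(q+o(1))\lambda_k$. Otherwise \eqref{eq-F1} and the
continuity of $N$ would make $h_k$ strictly increasing near $\ell_k$. Now decrease
$\ell$ from $\ell_k$, within the bounded range determined by $U$. As long as $h_k\ge m$
and $N\le3\lambda_k$, estimate \eqref{eq-F2} gives $N\le(q+o(1))\lambda_k$. Estimate
\eqref{eq-F1} then gives $h_k'\le o(1)$, so that $h_k\ge m+\delta-o(1)$. For large $k$
both conditions therefore persist throughout the range. This is impossible, because
$\tilde\chi v_k$ vanishes near its lower end.

Thus (c) holds, and Lemma~\ref{lem-geometry} gives $\dim\Sigma\le n-1$.
\end{proof}

\subsection{Bounded frequency}

\begin{proposition}\label{prop-bounded}
Let $d_0>n-1$, $\theta>0$ and $R\ge10$, and let $\eta$ be sufficiently small in terms
of $n,d_0,\theta,R$. Let $Q=Q(X,r,\lambda)$ be admissible with $\lambda<R^2$, and put
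\[
 \Sigma(Q)=\{Y\in Q^-:|u(Y)|+r|\nabla u(Y)|\le\eta\,\hf(Q)\}.
\]

\textup{(i)} In normalized coordinates, $\Sigma(Q)$ is covered by Euclidean balls
with radii $\rho_i\in[\eta,1/2]$ and $\sum\rho_i^{d_0}\le\theta$.

\textup{(ii)} If $\mu$ is as in Theorem~\ref{thm-local} and $0<\kappa\le\eta/2$, then
\[
 \mu\{Y\in Q^-\setminus\Sigma(Q):\Ob u(Y)\le\kappa\,\hf(Q)\}\le Cr^d\kappa^{\beta_0},
\]
where $\beta_0=\beta_0(n,d)>0$ and $C=C(n,d,R,\eta)$.
\end{proposition}
\begin{proof}
\noindent\emph{Step 1. We obtain uniform bounds.}

Let $v$ be $u/\hf(Q)$ in normalized coordinates. Then
$Q^-=\{|y|\le1,\ -1\le s\le s_Q\}$ for some $s_Q\in[0,1]$. Consider the vertex with
normalized coordinates $(0,2)$. We compare it with $X$ at time $s=-4$ by
\eqref{eq-compare}, and then use \eqref{eq-slope}. This shows that its Gaussian mass is
comparable to $\hf(Q)$ for $-4\le s\le s_Q$, with constants depending on $R$. By
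\eqref{eq-moment}, there is $C_0=C_0(n)\ge2$ such that, for small $\eta$,
\begin{equation}\label{eq-slices}
 c_R\le\norm{v(s)}_{L^2(B_{C_0})}\le\norm{v(s)}_{L^2(B_{3C_0})}\le C_R
 \qquad(-4\le s\le s_Q).
\end{equation}
Since $r\Lambda\le\eta R^2\le1$,
\[
 |\lambda\partial_sv-A:\nabla^2v|\le\eta R^2(|v|+|\nabla v|),
\]
and the oscillation of $A$ on this region is at most $C\eta$. So $v$ is bounded in
$W^{2,1}_p(B_{2C_0}\times(-3,s_Q))$ for every $p<\infty$. Consequently $\nabla v$ is
uniformly bounded and H\"older continuous, and $v$ is uniformly $\vartheta$-H\"older in
$s$ for every $\vartheta<1$.

\noindent\emph{Step 2. We prove \textup{(i)}.}

Suppose that (i) fails along a sequence $\eta_k\to0$. We extend each $v_k$ beyond
$s_{Q_k}$ by its final value and pass to a subsequence. Then $s_{Q_k}\to s_\infty$, and
$(v_k,\nabla v_k)\to(v,\nabla v)$ uniformly. The limit solves a parabolic equation
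with constant real coefficients and no lower-order terms in
$B_{2C_0}\times(-3,s_\infty]$. Its time slices are real analytic, and by
\eqref{eq-slices} none of them vanishes identically. The sets $\Sigma(Q_k)$ accumulate
only on the compact set
\[
 \mathcal S=\{|y|\le1,\ -1\le s\le s_\infty,\ v=\nabla v=0\}.
\]
As in Proposition~\ref{prop-large}, it suffices to prove $\dim\mathcal S\le n-1$.

On the slice $s=s_\infty$ this follows from analyticity. For $s<s_\infty$ we use the
usual stratification by vanishing order; compare \cite{HL}. After a linear change of
variables, the equation is the heat equation. At each point of $\mathcal S$, one of the
functions $f=\operatorname{Re}v$, $f=\operatorname{Im}v$ vanishes in $y$ to a finite
order $j\ge2$. Let $\mathcal S_j$ be the set where this $f$ has order exactly $j$. All
derivatives $\partial_y^\beta f$ with $|\beta|<j$ vanish on $\mathcal S_j$.

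We claim that at each point of $\mathcal S_j$ two of these derivatives have independent
space--time gradients. Let $p$ be the leading homogeneous part of $f$ in $y$ at that
point. The claim is clear if the vectors $\nabla\partial^\beta p$, $|\beta|=j-1$, span at
least a plane. Otherwise $p=c(\mathbf v\cdot y)^j$, with $|\mathbf v|=1$ and $c\ne0$. In
that case $\partial_{\mathbf v}^{j-1}f$ has nonzero spatial gradient. The function
$\partial_{\mathbf v}^{j-2}f$ has zero spatial gradient, while its time derivative is
$\Delta\partial_{\mathbf v}^{j-2}p=c\,j!\ne0$. This proves the claim. By the implicit
function theorem, $\mathcal S_j$ lies in countably many submanifolds of dimension $n-1$.

\noindent\emph{Step 3. We prove \textup{(ii)}.}

For type III the set is empty, since $r\le1$. For types I and II, its points satisfy
$|v|\le\kappa$ and $|\nabla v|\ge\eta/2$. By Step 1, it is covered by a bounded number of
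rectangles, on each of which $|\partial_if|\ge c\eta$ for some $i$ and some
$f\in\{\operatorname{Re}v,\operatorname{Im}v\}$.

Fix such a rectangle and a time interval in it of length at most $\kappa^{1/\vartheta}$,
containing a time $s_1$. Over this interval, the set projects into
$\{|f(\cdot,s_1)|\le C\kappa\}$. The latter meets each column of width $\kappa$ in the
$i$th direction in a set of diameter at most $C\kappa$. So it is covered by
$C\kappa^{1-n}$ balls of radius $\kappa$.

In the original variables we obtain sets $B_{\kappa r}(x)\times I$ with
$|I|\le\kappa r^2/\lambda\le\kappa r/\Lambda$. Each has measure at most $(\kappa r)^d$.
For type I a single time interval is enough, and the total is $Cr^d\kappa^{d-n+1}$. For
type II we need $C\kappa^{-1/\vartheta}$ intervals, and the total is
$Cr^d\kappa^{d-n+1-1/\vartheta}$. Since $d>n$ in this case, the exponent is positive for
$\vartheta$ close to $1$.
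\end{proof}

\subsection{Proof of the local estimate}\label{subsec-recursion}

\begin{proof}[Proof of Theorem~\ref{thm-local}]
Let $d_0=d$ for type I and $d_0=d-1$ for types II and III, so that $d_0>n-1$. We fix a
small $\theta=\theta(n)$, then $R$ as in Proposition~\ref{prop-large}, and then $\eta$ as
in Proposition~\ref{prop-bounded}, with $R\eta\le\rho_0/2$. From now on constants may
depend on $n$ and $d$. For $\alpha\in\R$, define
\[
 \M(\lambda,\alpha)=\sup_Q\frac{\lambda}{\Lambda_*r^d}\,
 \mu\{Y\in Q^-:\Ob u(Y)\le\e^{-\alpha\lambda}\hf(Q)\}.
\]
The supremum is over all admissible boxes $Q=Q(X,r,\lambda)$ with the given $\lambda$,
and is zero if there are none. The time interval of $Q$ is covered by
$C\Lambda_*/\lambda$ intervals of length $r^2/\Lambda$. Hence $\M\le C_1$ for all three
types.

\noindent\emph{Step 1. We subdivide an admissible box.}

Cover $\Sigma(Q)$ by the balls from part (i) of Proposition~\ref{prop-large} or
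\ref{prop-bounded}. The part of $\Sigma(Q)$ in a ball of radius $\rho_i$ is covered by
$C_n/\rho_i$ boxes $Q(Y,\rho_ir,\lambda)$ with $Y\in Q^-$. For type I we only need to cover
its intersection with $\{t=0\}$, and $C_n$ boxes suffice. These boxes are admissible,
because $\rho_i\le1/2$. Their widths $\tilde r$ satisfy
\[
 \sum(\tilde r/r)^d\le C_n\sum\rho_i^{d_0}\le C_n\theta\le1/8.
\]
If $\lambda\ge R^2$, we also cover $Q^-\setminus\Sigma(Q)$ by a bounded number of the boxes
in Proposition~\ref{prop-large}(ii).

Every box $\tilde Q$ obtained in this way has its center in $Q^-$ and width at least
$\eta r$. We change the vertex at the scale $4r^2/\lambda$ by \eqref{eq-compare}, and change
the scale by \eqref{eq-slope}. This gives $\hf(\tilde Q)\ge\e^{-C_2\lambda}\hf(Q)$.

Put $q=(1-(2R)^{-1})^{-1}\in(1,2)$. The two coverings and
Proposition~\ref{prop-bounded}(ii) show that, for $\alpha\ge\log(2/\eta)$,
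\begin{equation}\label{eq-recursion}
 \M(\lambda,\alpha)\le\frac18\M(\lambda,\alpha-C_2)+
 \begin{cases}
  C_3\M\bigl(\lambda/q,\,q(\alpha-C_2)\bigr),&\lambda\ge R^2,\\
  C_3\e^{-\beta_0\alpha},&\lambda<R^2.
 \end{cases}
\end{equation}

\noindent\emph{Step 2. We solve the recursion as in \cite{LM}.}

Choose $0<\beta\le\beta_0$ with $\e^{2\beta C_2}\le2$. Then choose
$\alpha_1\ge\log(2/\eta)$ so large that
\[
 2C_3\e^{-\beta(q-1)\alpha_1}\le\tfrac12,\qquad
 C_3\e^{-\beta_0\alpha_1}\le\tfrac12C_1.
\]
We claim that
\begin{equation}\label{eq-M}
 \M(\lambda,\alpha)\le C_1\e^{-\beta(\alpha-\alpha_1)}.
\end{equation}
This is trivial for $\alpha\le\alpha_1$. For $\alpha>\alpha_1$ we use induction on the
number of divisions by $q$ needed to bring $\lambda$ below $R^2$. For fixed $\lambda$ we use
a second induction, increasing $\alpha$ in steps of $C_2$. The first term on the right of
\eqref{eq-recursion} is then at most one quarter of the right side of \eqref{eq-M}. By the
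choice of $\alpha_1$, the second is at most one half of it. This proves \eqref{eq-M}.

\noindent\emph{Step 3. We return to the initial scale.}

Cover $B_{\rho_0}\times[-\sigma_0/2,0]$ by a bounded number of boxes $Q(X,\eta,\Lambda_*)$
centered in that set. By Proposition~\ref{prop-initial} and $R\eta\le\rho_0/2$, they are
admissible and satisfy $\hf(Q)\ge\e^{-C\Lambda_*}$. The measure in
Theorem~\ref{thm-local} is therefore at most $C\M(\Lambda_*,\alpha/C_*-C)$, and
\eqref{eq-M} finishes the proof.
\end{proof}

\subsection{Proof of the sublevel-set estimate}\label{subsec-global}

\begin{proof}[Proof of Theorem~\ref{thm-sublevel}]
Constants now depend on $\Omega,L,d$. We normalize $\norm{u(t_0)}_2=1$ and extend $A$ to
all times, keeping it constant in $t$ for $t\le0$ and for $t\ge T$. In nondivergence form,
\eqref{eq-main} implies
\begin{equation}\label{eq-nondiv}
 |\partial_tu-A:\nabla^2u|\le\norm a_\infty|u|+C(1+\norm b_\infty)|\nabla u|.
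\end{equation}

\noindent\emph{Step 1. We remove the boundary by reflection.}

Near a boundary point, a $C^{1,1}$ change of variables turns $\Omega$ into $\{x_n>0\}$ and
preserves the form of \eqref{eq-A} and \eqref{eq-nondiv}. Before reflecting, we straighten
the conormal direction by a regularized shear, a familiar device in boundary unique
continuation; compare \cite{AE}. Let $\xi(x',t)$ be the value of
$-(A^{in}/A^{nn})_{i<n}$ at $x_n=0$. With a smooth compactly supported kernel $\zeta$ of
integral one, put
\[
 \Xi(x,t)=x_n\int\xi(x'-x_ny',t-x_n^2s)\,\zeta(y',s)\dd y'\dd s.
\]
By \eqref{eq-A}, the derivatives of the integral of parabolic order $j\ge1$ are
$O(x_n^{1-j})$. Hence
\[
 |\nabla\Xi|+|\nabla^2\Xi|+|\partial_t\Xi|\le C,\qquad
 |\partial_t\nabla\Xi|\le C/x_n,\qquad
 |\nabla_{x'}\Xi|+|\partial_n\Xi-\xi|\le Cx_n.
\]
It follows that $|\nabla\Xi(x,t)-\nabla\Xi(x,s)|\le C|t-s|^{1/2}$: use the second bound if
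$x_n^2\ge|t-s|$, and the third otherwise.

The map $\Phi(x,t)=(x'+\Xi(x,t),x_n)$ is bi-Lipschitz in $x$ near the boundary, and it
fixes the boundary. It preserves the form of \eqref{eq-A} and \eqref{eq-nondiv}, with the
new matrix $\tilde A=\nabla\Phi\,A\,\nabla\Phi^{\mathsf T}$. On $x_n=0$,
\[
 \tilde A^{in}=A^{in}+\xi_iA^{nn}=0\qquad(i<n).
\]
We extend $u$ and the entries $\tilde A^{in}=\tilde A^{ni}$, $i<n$, oddly in $x_n$, and the
other entries evenly. The extension of $u$ is in $W^{2,1}_p$, and \eqref{eq-A} and
\eqref{eq-nondiv} hold across $x_n=0$.

\noindent\emph{Step 2. We apply the local theorem.}

For every $x_0\in\overline\Omega$ we now have \eqref{eq-nondiv}, in suitable coordinates,
on a full ball of fixed radius about $x_0$. An affine map and a fixed parabolic dilation
send $(x_0,t_0)$ to the origin and give \eqref{eq-A-local} on
$\overline B_4\times[-1,0]$. We extend the matrix to $\R^{n+1}$ by composing it with the
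nearest-point projection onto this cylinder. By \eqref{eq-window} and \eqref{eq-interior}
with $\varrho=c/\Lambda$, we have $|u|+|\nabla u|\le\e^{C\Lambda}$ for
$t_0-(2\Lambda)^{-1}\le t\le t_0$.

Consequently there is $r_1=r_1(\Omega,L)>0$ with the following property. If
\begin{equation}\label{eq-ball-mass}
 \norm{u(t_0)}_{L^2(\Omega\cap B_{r_1}(x_0))}\ge\e^{-k\Lambda}
\end{equation}
for some $k\ge1$, then $\e^{-C\Lambda}u$ satisfies \eqref{eq-local-hyp} in the new
coordinates, with $C_k\Lambda$ in place of $\Lambda$. The coordinate changes are
bi-Lipschitz in $x$ and Lipschitz in $t$. So the image of $\mu$, divided by a constant, is
of the same type as $\mu$. Theorem~\ref{thm-local} then gives \eqref{eq-sublevel} with
$\overline\Omega\cap B_{r_1}(x_0)$ in place of $\overline\Omega$, and with constants
depending also on $k$.

\noindent\emph{Step 3. We propagate the lower bound.}

Cover $\overline\Omega$ by a fixed finite family of balls $B_{r_1}(x_j)$ with
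$x_j\in\Omega$. One of them satisfies \eqref{eq-ball-mass} with $k=C$. Suppose that a ball
satisfies \eqref{eq-ball-mass} and meets another one inside $\Omega$. We apply Step 2 to a
multiple of Lebesgue measure on $\{t=t_0\}$. It shows that $|u(t_0)|\ge\e^{-C_k\Lambda}$ on
half of the overlap. Thus the second ball satisfies \eqref{eq-ball-mass} with a larger $k$.
Since $\Omega$ is connected, every ball is reached in a bounded number of steps. Summing
the estimates of Step 2 over the family proves \eqref{eq-sublevel}.
\end{proof}

\section{The whole space and sharpness}\label{sec-whole-space}

\subsection{Whole-space observability}

\begin{proof}[Proof of Theorem~\ref{thm-Rn}]
Let $\Lambda\ge K$, and let $t_0\in\mathcal A$ satisfy \eqref{eq-window}. We select good
cubes as in \cite[Section 5]{WZ}. Tile $\R^n$ by cubes $Q_j$ of side $R_0$, and let $Q_j^+$
be their unit neighborhoods. The faces of the cubes are $\nu_{t_0}$-null, since $d>n-1$. Put
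\[
 e_j=\int_{Q_j}|u(t_0)|^2\dd x,\qquad
 f_j=\Lambda\int_{t_0-1/\Lambda}^{t_0}\int_{Q_j^+}|u|^2\dd x\dd t.
\]
Bounded overlap and \eqref{eq-window} give $\sum f_j\le C_1\e^{2\Lambda}\sum e_j$. So the
indices with $e_j>0$ and $f_j\le2C_1\e^{2\Lambda}e_j$ carry at least half of $\sum e_j$.

For such an index, \eqref{eq-interior} gives $|u|+|\nabla u|\le\e^{C\Lambda}\sqrt{e_j}$ in
a fixed neighborhood of $Q_j$, for $t_0-(2\Lambda)^{-1}\le t\le t_0$. Steps 2 and 3 in the
proof of Theorem~\ref{thm-sublevel} therefore apply to $u/\sqrt{e_j}$, with $Q_j$ in place
of $\Omega$ and without any reflection. They show that
$|u(t_0)|\ge\e^{-C\Lambda}\sqrt{e_j}$ on a subset of $Q_j$ of $\nu_{t_0}$-measure at least
$m/2$. Summing over these indices, we get
\[
 \norm{u(t_0)}_2\le\e^{C\Lambda}\norm{u(t_0)}_{L^2(\nu_{t_0})}.
\]
Integration over $t_0\in\mathcal A\cap I$ gives \eqref{eq-tel-hyp}, with $\delta=0$,
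$\mathrm d\mf=T^{-1}\mathbf1_{\mathcal A}\dd t$ and
$\mathcal I=\int\norm{u(t)}_{L^2(\nu_t)}\dd\mf$. The proof of
Proposition~\ref{prop-telescoping} uses no property of $u$ other than \eqref{eq-energy}, so
it applies here and gives the theorem.
\end{proof}

\subsection{Failure at the endpoints}

\begin{proposition}\label{prop-sharp}
Let $A=\Id$ and $a=b=0$.

\textup{(i)} In every domain $\Omega$, Theorems~\ref{thm-main} and \ref{thm-boundary} fail
for $d=n$.

\textup{(ii)} If $\Omega$ is a ball, Theorem~\ref{thm-cost} fails for $d=n-1$.

\textup{(iii)} In \eqref{eq-one-time}, $\Lambda_{s,t}$ cannot be replaced by
$\Lambda_{s,t}^\beta$ with $\beta<1$.
\end{proposition}
\begin{proof}
Fix a ball $B\Subset\Omega$.

(i) The measure $\mu=c\mathbf1_B\dd x\otimes\delta_{T/2}$ satisfies the hypotheses of both
theorems with $d=n$. Take $0\ne f\in C_c^\infty(\Omega\setminus\overline B)$, and let $f_k$
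be the partial sums of its eigenfunction expansion. There are solutions with
$u_k(T/2)=f_k$. Since $f_k\to f$ in $H_0^1$, we have $\int(|u_k|+|\nabla u_k|)\dd\mu\to0$.
On the other hand, $u_k(T)\to\e^{T\Delta/2}f\ne0$.

(ii) A ball has an eigenfunction that is odd across a hyperplane through its center. The
corresponding solution vanishes on that hyperplane at all times. We take $\nu$ and $\nu_t$
to be a multiple of surface measure on it.

(iii) Let $\nu=c\mathbf1_B\dd x$, $x_0\in\Omega\setminus\overline B$ and
$0\ne f\in C_c^\infty(B_1)$. For small $t$, take $u(x,0)=f((x-x_0)/\sqrt t)$. The spectral
theorem and Jensen's inequality give $\norm{u(t)}_2\ge c\norm{u(0)}_2$, so
$\Lambda_{0,t}\le C/t$. The Gaussian bound for the heat kernel gives
$\int|u(t)|\dd\nu\le\e^{-c/t}\norm{u(0)}_2$. Letting $t\to0$ rules out every $\beta<1$.
\end{proof}

\end{document}
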